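# Minimum degree three suffices: Hamilton cycles in sparse random graphs and their cores, in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $c>3/2$, a uniformly random graph with $n$ vertices, $cn$ edges and minimum degree at least 3 is Hamiltonian with high probability, and a Hamilton cycle can be found in $O(n)$ time. The 3-core of the random graph process is Hamiltonian from the moment it appears. More generally, we prove the conjecture of Bollobás, Cooper, Fenner and Frieze on edge-disjoint Hamilton cycles in $k$-cores, for every $k\ge3$.

## 1. Introduction

Nenadov, Steger and Su [15] find a Hamilton cycle in $G(n,p)$ in $O(n)$ time when $p\ge C\log n/n$. Anastos [1] extended this down to the Hamiltonicity threshold. In $G(n,p)$ the factor $\log n$ is needed to eliminate vertices of small degree. The underlying question is whether, once such vertices are excluded, Hamilton cycles exist and are easy to find at every density.

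Let $G^{\delta\ge k}_{n,m}$ be uniform among the graphs on $[n]$ with $m$ edges and minimum degree at least $k$. For $m=O(n)$, minimum degree 2 is not enough, because three vertices of degree 2 may share a neighbour.

A graph on $n$ vertices has *property $\mathcal A_k$* if it contains $\lfloor (k-1)/2\rfloor$ edge-disjoint Hamilton cycles and, for even $k$, a further edge-disjoint matching of size $\lfloor n/2\rfloor$. Thus $\mathcal A_3$ is Hamiltonicity. Bollobás, Cooper, Fenner and Frieze [5] proved that $G^{\delta\ge k}_{n,cn}$ has $\mathcal A_k$ with high probability (whp) for $c\ge(k+1)^3$. They conjectured that the $k$-core of a random graph has $\mathcal A_k$ whenever it is non-empty. The best previous results are as follows.

- **Existence for $k=3$.** Frieze [10] proved Hamiltonicity for $c\ge10$, and Anastos and Frieze [4] for $c>2.662\ldots$. The first non-empty 3-core has $c\approx1.8$.
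- **Cores.** Krivelevich, Lubetzky and Sudakov [14] proved that non-empty $k$-cores are Hamiltonian for $k\ge15$, and Anastos [2] for $k\ge4$. For $k\ge4$ Anastos also proved a weakening of $\mathcal A_k$: the last Hamilton cycle is replaced by a 2-factor for odd $k$, and the matching has size $n/2-o(n)$ for even $k$.
- **Algorithms.** Frieze and Haber [12] find a Hamilton cycle in $G^{\delta\ge3}_{n,cn}$ in time $n^{1+o(1)}$ for sufficiently large $c$. Anastos [3] finds 2-factors in linear time for all $c>3/2$.

**Theorem 1.** Fix $k\ge3$ and $c>k/2$, and let $m/n\to c$. Then whp $G^{\delta\ge k}_{n,m}$ has property $\mathcal A_k$. A randomized algorithm running in $O(n)$ time finds the cycles and the matching whp.

**Theorem 2.** Fix $k\ge3$, and let $(G_t)_{t\ge0}$ be the random graph process on $n$ vertices. Whp, for all $t$ simultaneously, the $k$-core of $G_t$ is empty or has property $\mathcal A_k$.

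These theorems prove the conjecture of [5] and answer Problems 3, 4 and 23 in Frieze's bibliography [11], with $\mathcal A_k$ read as in [5]. The last of these problems asks for an $O(n\log n)$ algorithm. We do not treat the boundary case $c=k/2$. Random regular graphs are Hamiltonian [17], but our algorithm does not apply to them.

**Method.** With minimum degree three, Pósa rotations [16] need not branch. The constant $2.662$ comes from proving that they nevertheless reach many endpoints [13]. We do not need such a statement. Instead we hide a small linear number of edges. A single sequence of $\rho$ rotations visits $\rho$ endpoints. Each has a constant chance of owning a hidden edge, which sends the endpoint to a roughly uniform vertex. For large $\rho$ this search is supercritical, however the current path is arranged. We use it to absorb the cycles of an arbitrary 2-factor.

From [15] we take the plan of building a 2-factor and then merging its cycles, and the idea of enlarging targets as defects become rarer. Allowing rotations to split off long cycles is an idea of Cooper and Frieze [7]. Peeling the cycles off an almost perfect $(k-1)$-matching follows Anastos [2].

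**Conventions.** Put $L=\log n$. "With very high probability" (wvhp) means with probability $1-n^{-\omega(1)}$. We assume $n$ is large and omit harmless rounding. Running times refer to the word RAM. A *$b$-matching* is a spanning subgraph $F$ of maximum degree at most $b$. Its *deficiency* is $bn-2e(F)$, and its vertices of degree less than $b$ are *deficient*.

## 2. Thin graphs

A graph on $n$ vertices is *$K$-thin* if the following hold.

- **(T1)** Every non-empty vertex set $X$ has degree sum at most $K|X|\log(en/|X|)$.
- **(T2)** Every set $U$ with $|U|\le n/K$ spans at most $(1+10^{-6})|U|$ edges.
- **(T3)** Every set $U$ with $|U|\le ne^{-\sqrt L}$ spans at most $(1+L^{-0.4})|U|$ edges.
- **(T4)** Every set $U$ with $|U|\le L^{0.95}$ spans at most $|U|$ edges, and there are at most $n^{0.001}$ cycles of length at most $L^{0.9}$.

These properties pass to spanning subgraphs. By (T1), all degrees are at most $\Delta:=2KL$, and the number of vertices within distance $\ell$ of $X$ is at most
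$$|X|\bigl(2K\log(en/|X|)\bigr)^\ell. \tag{1}$$
By (T4), a ball of radius at most $L^{0.9}$ contains at most one cycle. For $\ell\le L^{0.1}$, at most $n^{0.002}$ vertices have a cycle in their ball of radius $\ell$.

Call a random graph $\Gamma$ *$C$-spread* if $\Pr(E\subseteq\Gamma)\le(C/n)^{|E|}$ for every edge set $E$.

**Lemma 3.** Let $\Gamma$ be $C$-spread.

(a) If $C\le3L$, then whp (T4) holds, with only $n^{o(1)}$ cycles of length at most $L^{0.9}$.

(b) If $C\ge2$ is constant, there is $K=C^{O(1)}$ such that the probability that $\Gamma$ satisfies (T4) but is not $K$-thin is $n^{-\omega(1)}$.

*Proof.* (a) The expected number of violating sets is at most $\sum_{u\le L^{0.95}}n^u(u^2C/n)^{u+1}=n^{-1+o(1)}$. The expected number of cycles in question is at most $\sum_{u\le L^{0.9}}C^u=n^{o(1)}$.

(b) Write $\ell=\log(en/u)$. A $u$-set violating (T1) meets at least $Ku\ell/2$ edges. For $K\ge2e^2C$, such a set exists with probability at most
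$$e^{u\ell}\Bigl(\frac{2eC}{K\ell}\Bigr)^{Ku\ell/2}\le e^{-u\ell(1+\log\ell)}=n^{-\omega(1)}.$$
For $\eta\le1$ and $u\le n/(eC)$, some $u$-set spans more than $(1+\eta)u$ edges with probability at most
$$(en/u)^u(eCu/n)^{(1+\eta)u}\le\bigl(e^3C^2(u/n)^\eta\bigr)^u.$$
By (T4), only $u>L^{0.95}$ matters. For $u\le ne^{-\sqrt L}$ and $\eta=L^{-0.4}$, the bound is at most $\exp(-L^{1.05}/2)$. For $ne^{-\sqrt L}<u\le n/K$ and $\eta=10^{-6}$, it is at most $2^{-u}$ if $K=(2e^3C^2)^{10^6}$. ∎

## 3. Hiding edges

Let $G=G^{\delta\ge k}_{n,m}$ with $m=O(nL)$, and fix $\theta\in(0,1]$. Every vertex *protects* $k$ of its edges, chosen uniformly at random. Every edge is *marked* independently with probability $\theta$. An edge is *hidden* if it is marked and protected by neither end. Let $N$ be the number of hidden edges and $H_0$ the graph of all other edges. Then $H_0$ has minimum degree at least $k$.

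Put $W=(k+1)^2$ and $\Lambda=6W^2$. Fix *labels* $i$ with *rates* $p_i$ satisfying
$$\sum_i p_i\le \frac N{12Wn}. \tag{2}$$
Orient each hidden edge at random. Give it label $i$ with probability $\pi_i=3Wp_in/N$, and the dummy label $*$ with the remaining probability $\pi_*\ge3/4$.

Our procedure starts from $H_0$ and makes *queries* $(u,v,i)$ with $i\ne*$, asking whether there is a hidden arc from $u$ to $v$ with label $i$. The *known graph* consists of $H_0$ and the edges found so far. We never repeat a query or query a known edge.

**Lemma 4.** Condition on $H_0$, the protections and all previous answers. A query $(u,v,i)$ succeeds with probability at most $\Lambda p_i/n$. If at most $N/2$ arcs have been found, it succeeds with probability at least $p_i/n$.

*Proof.* Every set of $N$ labelled arcs on distinct non-edges of $H_0$ that agrees with the answers is possible. Its probability is proportional to
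$$\prod_v\binom{d_G(v)}k^{-1}\prod_{\text{arcs}}\pi_{\text{label}}.$$
Moving one arc changes the first product by a factor between $1/W$ and $W$.

Take a configuration containing the arc $(u,v)$ with label $j$, possibly $j=*$. Replace this arc by a $*$-arc on a non-edge of $G$. There are $(1-o(1))n^2$ choices, and each result arises at most $N$ times. So this labelled arc has probability at most $2W\pi_jN/n^2$. This proves the upper bound, and shows that $uv$ is hidden with probability $o(1)$.

Now take a configuration in which $uv$ is not hidden. Replace any of its at least $N/2$ unfound arcs by $(u,v)$ with label $i$. Summing over the position and label of the removed arc gives
$$(1-o(1))\frac N2\le \frac{Wn^2}{\pi_i}\Pr(\text{success}).$$
This proves the lower bound. ∎

We next need an almost perfect $(k-1)$-matching. We use the following result.

**Theorem (Salez [18, Theorem 1]).** Let graphs with $n$ vertices and $O(n)$ edges converge locally to the unimodular Galton–Watson tree with degree generating function $\phi$. Put $d=\phi'(1)$ and
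$$f(t)=\frac1d\sum_{j=0}^{b-1}\frac{t^j\phi^{(j+1)}(1-t)}{j!},\qquad g(t)=\sum_{j=0}^{b}\frac{t^j\phi^{(j)}(1-t)}{j!}.$$
The least deficiency of a $b$-matching, divided by $n$, tends to the maximum on $[0,1]$ of
$$\Psi(t)=bg(t)+bg(f(t))-b-d\,f(t)f(f(t)).$$
Every maximizer satisfies $t=f(f(t))$.

**Lemma 5.** Let $m/n\to c>k/2$. There is $C=C(k,c)$ such that $G$ is $C$-spread and the following holds for every sufficiently small fixed $\theta$. Wvhp $N\ge\theta n/C$ and $H_0$ has a $(k-1)$-matching of deficiency at most $C\theta^2n$.

*Proof.* We use the standard description of $G$ (see [2, §2.1]). Take independent Poisson degrees conditioned to be at least $k$, with mean $2m/n$. Condition on their sum being $2m$, which has probability $\Theta(n^{-1/2})$. Pair the half-edges uniformly and condition on simplicity, which has probability $\Omega(1)$.

Let the edge set $E$ have degrees $j_v$. Given the degrees $d_v$, the pairing contains $E$ with probability at most $(e/m)^{|E|}\prod_v(d_v)_{j_v}$, where $(d)_j$ is the falling factorial. For independent degrees the product has expectation $e^{O(|E|)}$. By the local limit theorem, conditioning on the sum costs a factor $O(1)$ if $E$ meets at most $n/2$ vertices. Otherwise it costs $O(\sqrt n)\le e^{|E|}$. So $G$ is $O(1)$-spread.

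There are exactly $2m-kn=\Omega(n)$ unprotected half-edges. Azuma's inequality therefore gives $N=\Omega(\theta n)$ wvhp.

Put $b=k-1\ge2$. Let $\phi$ generate the limiting truncated Poisson law, with parameter $\lambda>0$. Then $f(0)=g(0)=1$ and $f(1)=g(1)=0$, so $\Psi(0)=\Psi(1)=0$. Since $\phi^{(k)}(x)$ is proportional to $e^{\lambda x}$, differentiation gives, for a constant $a>0$,
$$f'(t)=-a\,t^{b-1}e^{-\lambda t},\qquad bg'(t)=d\,tf'(t),\qquad \Psi'(t)=d\,f'(t)\,(t-h(t)),$$
where $h=f\circ f$.

We show that $\Psi<0$ on $(0,1)$, using log-concavity in the spirit of [6]. The Schwarzian derivative $Sf=(\log|f'|)''-\frac12((\log|f'|)')^2$ is negative on $(0,1)$. Hence so is $Sh=(Sf\circ f)(f')^2+Sf$. This means that $(h')^{-1/2}$ is strictly convex, so $h'=1$ at no more than two points. As $h$ fixes $0$ and $1$, Rolle's theorem leaves at most one further fixed point. Thus $\Psi$ has at most one interior critical point. Since $h'(0)=0$, the function $\Psi$ decreases near $0$. Therefore $\Psi<0$ on $(0,1)$.

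The graph of unmarked edges is a subgraph of $H_0$. Put $q=1-\theta$. Its local limit has degree generating function $\phi(\theta+qx)$, which replaces $f(t),g(t),d$ by $f(qt),g(qt),qd$. At a maximizer $t$, put $t'=f(qt)$. Then $t=f(qt')$, and the maximum equals
$$bg(qt)+bg(qt')-b-qd\,tt'. \tag{3}$$
As $\theta\to0$, the function being maximized tends uniformly to $\Psi$. Since (3) is symmetric, we may assume $t\to0$ and $t'\to1$.

Let $u=qt'$. Then $t=f(u)=O(1-u)$ and $1-t'=O(t^2)$. So $1-u\le\theta+O((1-u)^2)$, which gives $1-u\le2\theta$. Since $g\le1$, the value (3) is at most
$$bg(u)-d\,uf(u)=d\int_u^1f=O(\theta^2).$$

Finally, wvhp the empirical degree distribution is within $o(1)$ of its limit. For any such degree sequences, the percolated configuration model converges locally in probability to the tree above. Salez's theorem then bounds the expected deficiency by $O(\theta^2n)$. A switching or a change of one mark alters the deficiency by $O(1)$, so Azuma's inequality completes the proof. ∎

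For Theorem 2 we also need unbounded average degree.

**Lemma 6.** If $m/n\to\infty$ and $\theta=1$, then $H_0$ is $C$-spread for some $C=C(k)$.

*Proof.* Here $H_0$ consists of the protected edges. A graph together with its protections has probability proportional to $\prod_v\binom{d_G(v)}k^{-1}$. Condition on some given pairs, other than $uv$, being protected by given ends. It suffices to show that $uv$ is then protected with probability $O(1/n)$.

Suppose only $v$ protects $uv$. Transfer this protection to any of the $n-k-1$ pairs $vu'$ that $v$ does not protect. If $vu'$ is not an edge, add it and delete $uv$. Each result arises at most $2k$ times, and weights change by a factor of at most $W$. So this case has probability $O(1/n)$, as does the case that only $u$ protects $uv$.

If both ends protect $uv$, make the same transfer. If $vu'$ must be added, delete one of the at least $m-kn\ge n$ previously unprotected edges. In the result only $u$ protects $uv$. Each result arises at most $k$ times without a deletion and at most $kn^2$ times with one. So this case also has probability $O(1/n)$. ∎

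## 4. Reduction to one proposition

We stop the procedure if the known graph is not $K$-thin or more than $N/2$ arcs have been found. In the next proposition and its proof, such a stop is not counted as a failure. We may thus assume thinness and both bounds of Lemma 4. Those bounds hold conditionally on the past, so we may compare numbers of successes with binomial variables.

**Proposition 7.** There is $C_0=C_0(k)$ with the following property. Let $K\ge2$ and $0<\varepsilon\le K^{-C_0}$ be constants, and let $s\in\{1,2\}$. Let $H$ be a spanning subgraph of the known graph with minimum degree at least 3. Let $F\subseteq H$ be a given $s$-matching of deficiency at most $\varepsilon n$.

Using fresh labels of total rate at most $\varepsilon^{0.6}$, we wvhp find a Hamilton cycle (if $s=2$) or a matching of size $\lfloor n/2\rfloor$ (if $s=1$). It consists of edges of $H$ and newly found edges, and has $O(\varepsilon\log(1/\varepsilon)n)$ edges outside $F$. If $m=O(n)$, the running time is whp $O(n)$.

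The proof occupies Sections 5–7. We first deduce the theorems.

**Approximate matchings.** In a graph with $O(n)$ edges, a $b$-matching within $\varepsilon n$ of maximum can be found in $O(n)$ time for fixed $\varepsilon$. Replace each vertex by $b$ copies. Replace each edge $e=uv$ by two adjacent nodes $e_u,e_v$, joined to the copies of $u$ and of $v$ respectively. Then apply the linear-time $(1-\varepsilon')$-approximation algorithm for maximum matching [8], with a small enough $\varepsilon'$.

**Peeling.** Suppose $H$ has minimum degree at least $b+1\ge3$ and a $b$-matching $M$ of deficiency at most $\varepsilon n$.

If $b$ is even, put $s=2$. By Petersen's theorem, $M$ splits into $b/2$ edge-disjoint 2-matchings.

If $b$ is odd, put $s=1$. The weights $(1-L^{-0.95})/b$ on $M$ lie in Edmonds' matching polytope. Indeed, (T4) gives the constraints for odd sets of size at most $L^{0.95}$, and the degree bound gives the others.

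In both cases we can find an $s$-matching $F\subseteq M$ of deficiency at most $2\varepsilon n$. Apply Proposition 7 and delete its output from $H$ and $M$. The new $H$ has minimum degree at least $b-s+1$. Only $O(\varepsilon\log(1/\varepsilon)n)$ vertices still have $M$-degree above $b-s$. Trimming them leaves a $(b-s)$-matching of deficiency $O(\varepsilon\log(1/\varepsilon)n)$.

Start with $b=k-1$ and repeat until $b=0$. This yields $\mathcal A_k$, using total rate at most $\varepsilon^{0.55}$, provided $\varepsilon\le K^{-C_1}$ for a suitable $C_1=C_1(k)$.

**Proof of Theorem 1.** By Lemmas 3 and 5, $G$ is whp $K$-thin, with $K$ independent of $\theta$. We can start peeling with $\varepsilon=(C+1)\theta^2$. The total rate is $O(\theta^{1.1})$ and $N\ge\theta n/C$, so (2) holds for small $\theta$. Wvhp at most $N/2$ arcs have a label other than $*$. Hence whp the procedure succeeds within $O(n)$ steps, and we cut it off at that bound. ∎

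For Theorem 2 we need a stronger probability estimate.

**Lemma 8.** Fix $\alpha>0$. Uniformly for $(k/2+\alpha)n\le m\le nL/\alpha$, the probability that $G^{\delta\ge k}_{n,m}$ satisfies (T4) but not $\mathcal A_k$ is $n^{-\omega(1)}$.

*Proof.* Passing to subsequences, assume that $m/n$ has a limit. If the limit is finite, use the preceding proof without the time cut-off, together with Lemma 3(b).

If $m/n\to\infty$, take $\theta=1$. Then $N\ge m-kn$, so (2) permits any constant total rate. Let $B$ be a large constant. Use one label of rate $(k-1)B$ and further labels of total rate at most 1. By Lemmas 4 and 6, the union of $H_0$ and all non-dummy arcs is $O(B)$-spread. By Lemma 3(b), we may take $K=B^{O(1)}$.

Query every unknown pair with the first label. By Lemma 4, the known graph can be coupled to contain $k-1$ independent copies of $G(n,B/n)$. Wvhp these share $o(n)$ edges. Each whp has a cycle missing at most $2Be^{-B}n$ vertices [9]. By Azuma's inequality, each wvhp has a matching missing at most $3Be^{-B}n$ vertices. So we can peel with $\varepsilon=e^{-B/2}$, which is at most $K^{-C_1}$ for large $B$. ∎

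**Proof of Theorem 2.** Let the $k$-core have $\nu$ vertices and $\mu$ edges. Both $\nu$ and $2\mu-k\nu$ are non-decreasing in $t$. We show that whp both are $\Omega(n)$ as soon as the core is non-empty, which happens by time $kn$.

Whp $G_{kn}$ is $K$-thin for a constant $K$. By (T2), the first core then has more than $n/K$ vertices and appears after time $n/K$. By a standard second moment calculation, whp at least $\alpha n$ of the first $n/K$ edges are isolated in $G_{kn}$, for a constant $0<\alpha\le1/K$. These edges lie outside the core.

Fix $t\le kn$ and a set $U$ with $|U|\ge\alpha n$. Let $a(\mu)$ count the $t$-edge graphs whose core has vertex set $U$ and $\mu$ edges. Suppose $t-\mu\ge\alpha n/2$ and $2(\mu+1)-k|U|\le\eta n$. Moving a non-core edge into $U$ preserves the vertex set of the core. The moved edge then joins two vertices of core degree above $k$, and there are at most $(k+1)\eta n$ such edges. Hence
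$$a(\mu)\cdot\frac{\alpha n}2\cdot\frac{\alpha^2n^2}3\le a(\mu+1)\cdot(k+1)\eta n\cdot n^2.$$
For small $\eta$ this gives $a(\mu)\le a(\mu+1)/2$. Iterating $\eta n/5$ times shows that the event $\{\nu\ge\alpha n,\ t-\mu\ge\alpha n,\ 2\mu-k\nu\le\eta n/2\}$ has exponentially small probability. This proves the claim.

Given its vertex set and $\mu$, the core is distributed as $G^{\delta\ge k}_{\nu,\mu}$. By Lemma 3(a) applied to $G_{nL}$, whp all non-empty cores up to time $nL$ satisfy (T4). Lemma 8 and a union bound give the theorem for $t\le nL$. At time $nL$ the core is whp the whole graph, and adding edges preserves $\mathcal A_k$. ∎

## 5. Completing the factor

We now prove Proposition 7. Its first part settles the case $s=1$ and produces a 2-factor when $s=2$.

**Lemma 9.** Using total rate at most $\varepsilon^{0.6}/2$, we wvhp reduce the deficiency of $F$ to at most 1. We change $O(\varepsilon\log(1/\varepsilon)n)$ edges. Apart from answering queries, this takes $O(n)$ time.

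*Proof.* Go through the scales $z=2^j/\varepsilon\le n$ in increasing order. At the start of scale $z$ the deficiency is at most $n/z$. While it exceeds $\max(1,n/(2z))$, run a *round* with a fresh label of rate $z^{-0.7}$.

We show that a round takes time $O(nz^{-0.1})$ and wvhp makes at least $\max(1,nz^{-1.03})$ augmentations, each changing $O(\log z)$ edges. So a scale needs at most $z^{0.03}$ rounds, and the lemma follows by summing over $z$. Throughout we use $z\ge K^{C_0}$.

*Trees.* An alternating tree is rooted at a deficient vertex, which is its first leaf. To *extend* a leaf $u$, choose $3-s$ edges $uw\in H\setminus F$ and attach these *pivots* $w$. If a pivot is deficient, the tree contains an augmenting path. It is then *finished* and grows no further. Otherwise attach the $s$ $F$-neighbours of each pivot as leaves. An extension gives two leaves and adds at most four vertices.

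A *seed* is a tree obtained by 20 full levels of extension, or finished earlier. Call a vertex *clean* if its ball of radius 40 in $H$ is acyclic. Every clean deficient vertex is the root of a seed.

*Seeds for $z\le n^{0.99}$.* Greedily collect vertex-disjoint seeds, in constant time per deficient vertex. There are at least $n/(4z)-n^{0.002}\ge n/(8z)$ clean deficient vertices. Each lies within distance 80 of a collected root. By (1), we obtain at least $\lceil nz^{-1.01}\rceil$ seeds. Keep exactly that many.

*Seeds for $z>n^{0.99}$.* Here two seeds suffice. A unit of deficiency at $u$ can be shifted: add an edge $uw\in H\setminus F$ other than the edge just deleted, and delete another $F$-edge at $w$. If $w$ is deficient we augment instead, which ends the round. Otherwise there are at least two possible shifts at each step, and we fix two.

Try all $2^j$ sequences of $j=\lceil\sqrt L\rceil$ shifts. They trace distinct non-backtracking walks in a ball with at most one cycle. In such a ball, at most two non-backtracking walks have given ends and length. So the sequences reach at least $2^{j-1}$ vertices. Only $L^{O(1)}$ of these are unclean or within distance 80 of a prescribed vertex. Thus in time $n^{o(1)}$ we can move two units of deficiency to clean vertices more than 80 apart. These give two disjoint seeds.

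*Growth.* Suppose we have $q$ disjoint trees with at most $8\sigma$ vertices each, and each unfinished tree has $\sigma$ designated *active* leaves. Initially $\sigma=2^{20}$. Extend the active leaves, one pivot at a time. If a pivot or one of its $F$-neighbours is already in the forest, skip the pivot and record a *conflict*.

Let $U$ consist of the resulting forest and the skipped pivots, so $|U|\le12q\sigma$. Each conflict gives an edge inside $U$ that is in neither $F$ nor the forest, and each such edge is counted at most twice. Each skipped pivot outside the forest has an $F$-edge into it. So with $\chi$ conflicts, $U$ spans at least $|U|-q+\chi/2$ edges. By (T2),
$$\chi\le2(12\cdot10^{-6}q\sigma+q)\le3\cdot10^{-5}q\sigma.$$
Discard the at most $q/8000$ trees with more than $\sigma/4$ conflicts. In each remaining unfinished tree, declare $\lceil3\sigma/2\rceil$ new leaves active. This restores the hypothesis.

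Stop when $\sigma\ge z^{0.9}$. We always have $q\sigma\le4nz^{-0.1}$, which justifies the use of (T2) and gives the time bound. There are at most $2.5\log z$ levels, so at least a fraction $z^{-0.001}$ of the trees survive. No tree is discarded when $q<8000$.

*Linking.* If at least half the surviving trees are finished, augment along them. Otherwise there are $q'\ge\max(2,nz^{-1.02})$ unfinished trees. Query all unknown pairs of active leaves in different trees. By (T2), there are at least $\sigma^2/2$ such pairs between any two trees. An edge found between two trees gives an augmenting path between their roots.

Take a maximal matching of linked trees. If it has fewer than $q'/4$ pairs, then more than $q'/2$ trees are pairwise unlinked. Such a set contains at least $q'^2/9$ pairs of trees, so this has probability at most
$$2^{q'}\exp\Bigl(-\frac{q'^2z^{1.1}}{18n}\Bigr)\le\exp(-q'z^{0.08}/20)\le\exp(-n^{0.04}/20).$$
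Otherwise we obtain the required number of disjoint augmenting paths. ∎

## 6. Sweeps

From now on $s=2$. We use six more labels, each of rate $p=\varepsilon^{0.6}/12\le1/(2\Lambda)$. Five of them drive depth-first searches, called *sweeps*. Before each sweep we add to $H$ all edges found so far in this application of Proposition 7. During a sweep, $H$ is fixed.

### Moves

A *state* is a spanning subgraph consisting of one path and some cycles, all vertex-disjoint. One end $x$ of the path is *active*. The other end $y$ is the *anchor*. Each sweep has a parameter $D\le\infty$, and cycles of length less than $D$ are *short*.

A *move* at an end $u$ of a path adds an edge $uw$ to a *pivot* $w$ of degree 2, and deletes one of the two old edges $wu'$. The end is now $u'$. Unless specified otherwise, the added edge is the first edge of $H$ at $u$ that is absent from the current subgraph and was not just deleted. It exists because $H$ has minimum degree at least 3. Successive moves therefore trace a non-backtracking walk.

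A move is *safe* if it creates no short cycle. One of the two deletions is always safe. If $w$ lies on the path of $u$, take the Pósa rotation. Otherwise neither deletion creates a cycle. All ties are broken by a fixed rule.

### Doors

A *door of width $r$* for a short cycle $C\subseteq H$ consists of an edge $vv'$ of $C$ and a vertex set $Q\ni v,v'$, its *region*, with the following property. Let $F\supseteq C$ be any state whose ends $x,y$ lie outside $Q$ and whose edges meeting $Q$ all belong to $H$. Then $F$ determines $r$ distinct *targets* in $Q$. A newly found edge from $x$ to a target $t$ yields $r$ states with anchor $y$ and distinct active ends in $Q$. Each arises from $F$ by adding $xt$, deleting $vv'$, and otherwise changing only edges of $H[Q]$.

We use three kinds of door.

**Narrow doors.** Here $Q=\{v,v'\}$ and $r=1$. The target is $v$, and the new state is $F+xv-vv'$. No cycle is created.

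For the other two kinds, suppose that the balls of radius $2j$ around $v$ and $v'$ in $H-E(C)$ are disjoint trees meeting $C$ only in their centres. Let $Q$ be their union. After $vv'$ is deleted, any $j$ moves from $v$ or $v'$ run outwards in the corresponding tree.

**Wide doors** have $r=2^j$. The targets are the ends reached by all $2^j$ sequences of $j$ moves from $v$. After joining $x$ to a target, take all $2^j$ sequences of $j$ moves from $v'$. Each resulting state has at most $2j+1$ new cycles, all meeting $Q$.

**Careful doors** have $r=j$ and create no short cycle. Make $j$ safe moves from $v$, such that the moving end and $x$ are never the two ends of a path with fewer than $D$ vertices. This is always possible:

- if the pivot lies on the path of the moving end, rotate;
- if it lies on a cycle, take either deletion;
- if it lies on the other path, choose a deletion after which the new end is not connected to $x$.

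The $j$ successive ends are the targets. Joining $x$ to a target, in the subgraph where that target is an end, creates no short cycle. Then make $j$ safe moves from $v'$ and take the state after each.

### The search

Put $\rho=\lceil\sqrt{\log L}\,\rceil$. A sweep has a fresh label and the following data.

- A duration $T$ with $nL^{-2}\le T\le nL^{-0.1}$.
- A collection of doors with pairwise disjoint regions.
- A *reserved set* $Z$ containing all regions, with $|Z|\le T/2$.
- An initial stack of $L^2$ states contained in $H$. Their active ends are distinct and lie outside $Z$. Their anchors lie in $Z$ but in no region.

We require that using a wide door cannot create a cycle that has a door.

Let $X$ be the set of all active ends that have appeared on the stack, together with the heads of all arcs used so far in the sweep. Repeat the following $T$ times. Pop the top state $F$, with active end $x$, and query all unknown pairs $(x,w)$. Do nothing further unless exactly one arc $(x,w)$ is found. In that case:

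1. **Door step.** If $w$ is a target of an unused door whose cycle lies in $F$, push the $r$ resulting states. The door is now used.
2. **Ordinary step.** Otherwise attempt $\rho$ safe moves, the first adding $xw$. Abandon the attempt if a pivot or new end repeats or lies in $X\cup Z$. If the attempt succeeds, push the $\rho$ successive states.

No vertex is the active end of two states, so no query is repeated. Active ends and used arcs avoid the regions of unused doors, so those doors remain applicable. No step creates a cycle that has a door.

The pushed states are the *children* of the popped state. Put $\gamma=p/4$. The sweep *completes* if the stack never empties and has at least $\gamma\rho T/2$ states at the end. Its *output* is then the top $T$ states. Let $F^*$ be the parent of the lowest of them. All output states descend from $F^*$.

**Lemma 10.** The sweep completes wvhp. Let $\mathcal C$ be a fixed family of cycles having $\ell$ doors in total, all of width $r$, where $\ell r\ge L^{1.1}$. Then
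$$\Pr(\text{the sweep completes and }F^*\text{ contains every cycle of }\mathcal C)\le2\exp(-\kappa\,\ell rT/n),$$
where $\kappa=\kappa(p)>0$.

*Proof.* At any pop, and for any $w$ with $xw$ unknown, the probability that exactly the arc $(x,w)$ is found is at least
$$\frac pn\Bigl(1-\frac{\Lambda p}n\Bigr)^n\ge\frac p{2n}. \tag{4}$$
The ordinary step succeeds if the ball of radius $2\rho$ around $w$ in $H$ is acyclic and avoids $X\cup Z$. We have $|X\cup Z|\le2\rho nL^{-0.1}$ and $(2K\log L)^{2\rho}=L^{o(1)}$. By (1), all but $o(n)$ vertices $w$ qualify. So each pop is an ordinary success with conditional probability at least $\gamma$.

Let $\xi\ge-1$ be the change in stack height at a pop, and put $\zeta=1-\gamma/2$. Since $\rho\to\infty$,
$$\mathbb E(\zeta^{\xi}\mid\text{past})\le(1-\gamma+\gamma\zeta^\rho)/\zeta\le\zeta. \tag{5}$$
Thus $\zeta^{\text{height}}$ is a supermartingale, and the stack empties with probability at most $\zeta^{L^2}$. Wvhp there are at least $0.9\gamma T$ ordinary successes. So the sweep completes wvhp.

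Every state below the output is initial or is a child of $F^*$ or of one of its ancestors. Door steps push at most $|Z|$ states in total, and an ordinary step pushes at most $\rho$. Hence, if the sweep completes, $F^*$ has at least $\gamma T/3$ proper ancestors.

Call a state *intact* if it contains every cycle of $\mathcal C$, and *broken* otherwise. Descendants of broken states are broken. So if $F^*$ is intact, at least $\gamma T/3$ intact states were popped before it. Put
$$\mu=\frac{\gamma p\,\ell rT}{24n},\qquad a=\lceil\min(\ell,\mu)/2\rceil.$$
We distinguish whether $a$ doors of $\mathcal C$ were used before $F^*$ was popped.

While fewer than $a$ have been used, an intact state has at least $\ell r/2-\Delta\ge\ell r/4$ targets in unused doors of $\mathcal C$ that are not known neighbours of its active end. By (4) and Chernoff's bound, the probability that fewer than $a$ doors are used by the end of $\gamma T/3$ intact pops is at most $e^{-\mu/8}$.

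Now suppose that at least $a$ are used before an intact state is popped. They produce $ra$ broken states. Every state pushed above a broken state in a later step is a descendant of the same step or of a state lying above it. In particular, while any of the $r$ states from one door step remains on the stack, only these states and their descendants are popped. So all $ra$ states are popped before that intact pop.

Each maximal run of broken pops before the intact pop lowers the stack, since it pushes only broken states and ends with an intact state on top. So the sum of $\xi$ over these broken pops is at most zero. By (5), the product of $\zeta^{\xi-1}$ over broken pops is a non-negative supermartingale starting at 1. It has now reached at least $\zeta^{-ra}$, which has probability at most $\zeta^{ra}\le\zeta^{\mu/2}$. Adding the two bounds proves the lemma. ∎

## 7. From a 2-factor to a Hamilton cycle

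Let $F_0$ be the 2-factor from Lemma 9. First query all unknown pairs, in both directions, with one label, and add the edges found to $H$. Conditionally on the past, each vertex obtains degree at least $L^{0.8}$ with probability $n^{-o(1)}$. So wvhp at least $\sqrt n$ vertices do. Call them *large*.

We run five sweeps. Each sweep after the first starts from $L^2$ output states of its predecessor whose active ends avoid the new set $Z$. Such states exist because in every case $|Z|$ is at most half the previous duration. They have a common anchor $y$. In the first four sweeps, $Z$ consists of the regions and the anchors.

### Sweep 1: few short cycles remain

Take $D=L^7$ and $T=nL^{-0.1}$. Call a cycle *tiny* if its length is at most $L^{0.9}$. Give each tiny cycle of $F_0$ one wide door with $j=\lceil L^{0.1}\rceil$. By (T4), the required trees exist and the regions are disjoint, with total size at most $n^{0.002}$. Also by (T4), using a wide door creates no tiny cycle, since that would give two tiny cycles within distance $2j$.

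Choose $L^2$ disjoint edges $xy$ of $F_0$ outside these regions, with $y$ large. The initial states are the graphs $F_0-xy$, with anchor $y$. Give $L^{0.75}$ disjoint narrow doors to every short, non-tiny cycle that avoids these edges and the wide regions. Then wide doors cannot create a cycle that has a door, and $|Z|=O(nL^{-0.15})\le T/2$.

By Lemma 10 applied to single cycles, wvhp $F^*$ has no tiny cycle. Put $q=\lceil n\exp(-L^{0.6})\rceil$. The probability that the sweep completes and $F^*$ contains $q$ cycles with narrow doors is at most
$$2\binom nq\exp(-\kappa qL^{0.65})=n^{-\omega(1)}.$$
At most $n^{0.01}$ short cycles had no door or were created by wide doors. So wvhp $F^*$ has at most $2q$ short cycles, none of them tiny. No wide door is used in passing from $F^*$ to a descendant. Hence every short cycle of an output state is a cycle of $F^*$.

### Sweep 2: no short cycles remain

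Keep $D$ and $T$, and put $r=\lceil L^{0.3}\rceil$. Let $\mathcal C$ be the family of short cycles of the state $F^*$ just obtained.

**Lemma 11.** Each $C\in\mathcal C$ can be given at least $|C|/4$ careful doors of width $r$, with all regions disjoint and avoiding $y$.

*Proof.* Let $\mathcal C'\subseteq\mathcal C$ be non-empty, with vertex set $Y$. Call $v\in Y$ *crowded* if $H-E(\mathcal C')$ contains a *witness* with at most $4r+1$ edges, of one of two forms:

- a path from $v$ to another vertex of $Y$;
- a cycle together with a possibly trivial path from $v$ to it.

Suppose $h$ vertices are crowded. Take the union of $\mathcal C'$ and one witness for each. It has minimum degree at least 2, and at least $h$ vertices of degree at least 3. It has at most $|Y|+(4r+1)h\le ne^{-\sqrt L}$ vertices. By (T3),
$$h/2\le L^{-0.4}\bigl(|Y|+(4r+1)h\bigr),$$
so $h\le3L^{-0.4}|Y|$. Hence some $C\in\mathcal C'$ has at most $3L^{-0.4}|C|$ crowded vertices.

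Call a vertex of $C$ *quiet* if no crowded vertex is within distance $4r$ of it along $C$. All but $o(|C|)$ vertices are quiet. The balls of radius $2r$ in $H-E(C)$ around quiet vertices are disjoint trees meeting $C$ only in their centres. Choose at least $|C|/3$ disjoint edges of $C$ with quiet ends as doors, and discard the door whose region contains $y$, if there is one.

A quiet vertex has distance more than $4r$ in $H$ from every other cycle of $\mathcal C'$. Otherwise, the vertex at which a shortest connecting path first leaves the edges of $C$ would be crowded. So the chosen regions are disjoint from any regions chosen later for the other cycles of $\mathcal C'$. Start with $\mathcal C'=\mathcal C$, remove $C$, and repeat. ∎

Each $C\in\mathcal C$ has length more than $L^{0.9}$. By Lemma 10, it survives in the new $F^*$ with probability at most $2\exp(-\kappa L^{1.1}/4)$. No short cycle is created. So wvhp all cycles of all output states have length at least $L^7$.

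### Sweeps 3 and 4: a Hamilton path

From now on take $D=\infty$, so that no cycle is ever created. Both sweeps have $T=nL^{-2}$.

Sweep 3 has no doors. Its purpose is to make all cycles of its output states belong to a single state $F^*$.

In Sweep 4, give each cycle of that state $L^4$ disjoint narrow doors. There are at most $nL^{-7}$ cycles, so $|Z|=O(nL^{-3})$. By Lemma 10, each cycle survives with probability at most $2\exp(-\kappa L^2)$. So wvhp all output states are Hamilton paths.

### Sweep 5: closing the path

Take $T=nL^{-0.1}$ and no doors. Put $r=\lceil L^{0.8}\rceil$, and let $Z$ be the ball of radius $2r$ around $y$ in $H$. It has $n^{o(1)}$ vertices and at most one cycle. So all but at most two of the edges at $y$ lead into disjoint tree branches of the ball.

Consider a popped Hamilton path with active end $x$. We have $x\notin Z$, and all path edges meeting $Z$ belong to $H$. For each tree branch not containing the path edge at $y$, make $r$ rotations from $y$ into that branch, keeping $x$ fixed. Since $y$ is large, this gives at least $(L^{0.8}-3)r$ distinct vertices joined to $x$ by a Hamilton path. If the arc found at $x$ leads to one of them, we stop with a Hamilton cycle.

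At most $\Delta$ of these vertices are known neighbours of $x$. By (4), each pop closes the cycle with probability $\Omega(L^{1.6}/n)$. So we succeed wvhp within $T$ pops, and whp within $nL^{-1.5}$ pops.

The five sweeps change $o(n)$ edges in total. It remains to bound the running time.

### Running time when $m=O(n)$

**Queries.** The protections, marks and labels are sampled in $O(n)$ time; there are $O(n^{0.03})$ labels. Radix sort the edges of $H_0$, so that their order carries no information. Radix sort the hidden arcs by label, tail and head. All queries of a round are answered by scanning the arcs with its label. Those of a pop are answered by scanning the arcs with its label and tail. Each arc is scanned once.

**Moves.** Cut each component with at least $D$ vertices into consecutive blocks of between $D$ and $2D$ vertices. Make each smaller component a single block. Store each block in a balanced search tree with subtree sizes and reversal flags. This structure is built in $O(n)$ time.

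An edge update needs $O(1)$ splits, joins and reversals, and so takes time $O(\log\min(D,n))$. In the same time we can test whether two vertices are the ends of a path with fewer than $D$ vertices. This is the only test needed to choose a move. For each cycle with a door, we also keep a count of its missing edges.

**The stack.** Store each state by its parent and the moves leading from that parent, and backtrack by undoing moves. This takes $O(\rho)$ amortized updates per pop, apart from wide and careful doors. Sweeps 1 and 2 therefore cost $O(\rho nL^{-0.1}\log L)$. Sweeps 3 and 4 cost $O(\rho n/L)$. Sweep 5 whp costs $O(\rho nL^{-0.5})$. All these are $o(n)$.

An initial state is constructed, in $O(n)$ time, only when its pop finds exactly one arc. By Lemma 4 and the proof of Lemma 10, whp the first such pop is an ordinary success. Its descendants are then exhausted with probability at most $\zeta^\rho=o(1)$. So whp there is one construction per sweep.

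**Doors and closing.** Targets are computed only when an arc enters the relevant region, or enters $Z$ in Sweep 5. Each vertex receives at most $\Delta$ arcs. Wide doors therefore cost $n^{0.002+o(1)}$ in total, and the closing tests cost $n^{o(1)}$.

In Lemma 11, being crowded depends on a ball of size $\exp(O(L^{0.3}\log L))$. It needs rechecking only when a cycle meeting that ball is removed. So constructing and using the careful doors costs $q\exp(O(L^{0.3}\log L))=o(n)$.

The total time is whp $O(n)$. This completes the proof of Proposition 7, and hence of Theorems 1 and 2. ∎
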